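\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\bp}{{\mathbb P}}
\newcommand{\cc}{\bar{C}}
\newcommand{\kb}{\bar{\kappa}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Classification of rational cuspidal projective curves whose singularities have one Puiseux pair}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A classical problem asks which collections of local topological types occur as the singularities of a complex plane curve $C$ of degree $d$. It is difficult even when $C$ is rational and cuspidal, that is, homeomorphic to a sphere. Fern\'andez de Bobadilla, Luengo, Melle-Hern\'andez and N\'emethi \cite{FLMN} solved it for rational curves with a single cusp which has one Puiseux pair. In this article we remove the restriction on the number of cusps.

A cusp is of type $(a,b)$, with $a,b>1$ coprime, if it has the topological type of $y^a=x^b$. We write $\vp_j$ for the Fibonacci numbers, with $\vp_1=\vp_2=1$.

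\subsection{Theorem.}\label{main} {\em A nonempty collection of pairs is the collection of types of the cusps of a rational cuspidal plane curve of degree $d$ if and only if it is one of the following.

\smallskip\noindent
One cusp (this is the list of \cite{FLMN}; here $j\geq5$ is odd):

(a) $(d-1,d)$;

(b) $(d/2,2d-1)$, with $d$ even;

(c) $(\vp_{j-2}^2,\vp_j^2)$, with $d=\vp_{j-2}\vp_j$;

(d) $(\vp_{j-2},\vp_{j+2})$, with $d=\vp_j$;

(e) $(3,22)$, with $d=8$;

(f) $(6,43)$, with $d=16$.

\smallskip\noindent
Two cusps:

(g) $(m,d),(d-m,d)$, with $2\leq m\leq d-2$ and $\gcd(m,d)=1$;

(h) $(m,n),(m,4m-n)$, with $d=2m\geq4$, $2\leq n<2m$ and $\gcd(m,n)=1$;

(i) $(d-u,d-1),(u,(\gamma+2)u+1)$, with $d=(\gamma+2)u-\gamma$, $u\geq2$, $\gamma\geq1$;

(j) $(u+1,u+2),(u,3u+1)$, with $d=2u+1$, $u\geq3$;

(k) $(a,4a+1),(2,2a+1)$, with $d=2a+1$, $a\geq2$.

\smallskip\noindent
Three or more cusps:

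(l) $(d-2,d-1),(2,2i+1),(2,2j+1)$, with $i,j\geq1$ and $i+j=d-2$;

(m) $(2,5),(2,5),(2,5)$, with $d=5$;

(n) $(2,7),(2,3),(2,3),(2,3)$, with $d=5$.}

\medskip

All these curves are known to exist. For (a)--(f) see \cite{FLMN}. The curves $x^my^{d-m}=z^d$ and $(xz-y^2)^m=y^nz^{2m-n}$ realize (g) and (h). The cases (i), (j), (k) are the types $\mathcal D(\gamma,u,1)$, $\mathcal A(1,u,1)$, $\mathcal G(a+1)$ of \cite[Theorem 1.2]{PP1}. The family (l) is constructed in \cite{FZ}, and the two quintics appear in \cite{Nam}. What we prove is that there is nothing else.

\subsection{Remarks.} (1) The theorem of \cite{FLMN} was extended to one cusp with two Newton pairs by Liu and Bodn\'ar \cite{Bod}, and to more pairs in low degree by DeVleming and Singh \cite{DS}. For several cusps, earlier classifications assume that one multiplicity is close to $d$ \cite{FZ,Fe}, that the strict transform of $C$ has self-intersection $-1$ \cite{To}, or that the cusps are weighted homogeneous \cite{Dim}. Palka and Pe\l ka \cite{PP1,PP2} classified all rational cuspidal curves with complement of log general type {\em assuming} the Negativity Conjecture of \cite{Pa}. Theorem \ref{main} confirms their list unconditionally for cusps with one Puiseux pair. Its main content is the case of two cusps.

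(2) Let $(X,D)$ be the minimal log resolution of $(\bp^2,C)$, and let $\cc$ be the strict transform of $C$. Three integers organize the proof:
$$\gamma=-\cc^2,\qquad \kb=\kb(\bp^2\setminus C),\qquad \nu=K_X\cdot(K_X+D).$$
In (g) and (h) we have $\gamma=0$ and $\kb=1$. In (e), (f) and (i)--(n) we have $\kb=2$ and $\nu=0$. Hence the weak rigidity conjecture of Flenner and Zaidenberg, $h^0(2K_X+D)=0$, holds for all curves with $\kb=2$ whose cusps have one Puiseux pair. By \cite[Theorem 1.2]{PP1}, the curves (i)--(l) are determined by their types up to projective equivalence.

(3) The main step is Lemma \ref{identity}. It rewrites the genus formula as an identity in which B\'ezout's theorem controls the signs of the terms. Combining the genus formula with the numbers $M_i$ below is an idea from \cite{MS,Or}. The auxiliary curves of Fibonacci degree and the auxiliary cubic are modelled on \cite{Kash,Or,FLMN}. The use of boundary coefficients $1/2$ comes from \cite{Pa}, and the use of the spectrum from \cite{FLMN}. No computer search is needed.

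(4) We do not obtain the classification for cusps with arbitrarily many Puiseux pairs. In particular, the Negativity Conjecture for general bicuspidal curves is not proved here.

\section{Restrictions and bounds}

\subsection{Notation.}\label{not} Let $z_1,\dots,z_c$ be the cusps, with $c\geq2$. Let $(a_i,b_i)$, $a_i<b_i$, be their types, in decreasing lexicographic order. Write $b_i=k_ia_i+r_i$ with $0<r_i<a_i$, and put
$$\mu_i=(a_i-1)(b_i-1),\qquad s_i=\frac1{a_i}+\frac1{b_i},\qquad M_i=a_i+b_i-k_i-3.$$
We abbreviate
$$(a,b,k,r)=(a_1,b_1,k_1,r_1),\qquad (u,v)=(a_2,b_2),\qquad q=a-u\geq0.$$
The multiplicity sequence of $z_i$ is given by Euclid's algorithm. It begins with $k_i$ copies of $a_i$, followed by $r_i$.

Choose local coordinates at $z_i$, of weights $a_i$ and $b_i$, in which $C$ has initial form $y^{a_i}-x^{b_i}$. Let $\ord_i$ be the weighted order, and let $Y\to\bp^2$ be the weighted blow-up of all the cusps. The surface $Y$ is obtained from $X$ by contracting the $2c$ maximal twigs of $D$. The exceptional curve $E_i\subset Y$ has $E_i^2=-1/(a_ib_i)$. It carries two cyclic quotient singularities, of order $b_i$ on $\{x=0\}$ and of order $a_i$ on $\{y=0\}$. The curve $\cc$ meets $E_i$ transversally in one other point. The genus formula $\sum\mu_i=(d-1)(d-2)$ gives
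\begin{equation}\label{basic}
\sum a_ib_i=d^2+\gamma,\qquad \sum(a_i+b_i)=3d+\gamma+c-2.
\end{equation}
Let $H$ be the class of a line, and put
$$P=K_Y+\cc+\sum E_i=(d-3)H-\sum a_ib_i(1-s_i)E_i.$$
Then $P\cdot E_i=1-s_i$, $P\cdot\cc=c-2$ and $P^2=\gamma+5-\sum(a_i/b_i+b_i/a_i)$. The two twigs over $z_i$ have inductances $1-a_i/b_i$ and $1-r_i/a_i$, and $(K_X+D)^2=\nu-2$. Therefore
\begin{equation}\label{nu}
\begin{gathered}
P^2=\nu-2+\sum\Big(2-\frac{a_i}{b_i}-\frac{r_i}{a_i}\Big),\\
\nu=\gamma+7-2c-\sum k_i,\qquad \sum M_i=3d-9+\nu .
\end{gathered}
\end{equation}

\subsection{Known results.}\label{known} We use the following facts about rational cuspidal curves.

(a) There are at most four cusps, and four occur only for the quintic (n) \cite{KP}.

(b) One has $d<3a$ \cite{MS}.

(c) If $c\geq3$ then $\kb=2$ \cite{Wak}. If $c=2$ then $\gamma\geq0$, and $\kb=2$ exactly when $\gamma\geq1$ \cite[Theorem 1]{To}.

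(d) If $\kb=2$ then $(X,D)$ is almost minimal (\cite{MT}, see \cite[\S2.2]{PP1}), so $P$ is nef and big. The pull-back of $P$ rounds up to $K_X+D$. Hence Kawamata--Viehweg vanishing gives $\nu=h^0(2K_X+D)\geq0$ (cf. \cite{ZO}).

(e) The curves of degree $d\leq6$ are classified in \cite{Nam,Fe}. Those whose cusps have one Puiseux pair are exactly the curves of degree at most $6$ in Theorem \ref{main}.

\smallskip
The case $c=2$, $\gamma=0$ is treated in Section \ref{zero}. {\em Everywhere else we assume that $c\in\{2,3\}$, $\kb=2$ and $d\geq7$.} In particular $a\geq3$.

\subsection{Lemma. The B\'ezout bounds.}\label{bez} {\em
(a) Among the multiplicities of $C$ at $z_1,\dots,z_c$ and at the infinitely near points, any two have sum at most $d$, and any five have sum at most $2d$. If $c=2$ then $k+k_2\geq4$.

(b) $3d\geq\min(8a,a+b)$.

(c) Let $m,n,n'$ be consecutive terms of the sequence $1,1,2,5,13,34,\dots$, and assume $(a,b)\neq(m,n')$. Then
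$$nd>\min(n'a,mb),\qquad mnd\geq u+\min(n^2a,m^2b).$$
In particular $d>\min(2a,b)$ and $2d>\min(5a,b)$.}

\begin{proof} (a) Pass a line through the two points of largest multiplicity, and a conic through the five. If $c=2$ and $k+k_2\leq3$, we get $a+u\leq d$ and $b+v\leq2d$. This contradicts \eqref{basic}, as $\gamma\geq1$.

(b) At most nine monomials have weight less than $\min(8a,a+b)$. So some cubic has $\ord_1\geq\min(8a,a+b)$.

(c) We have $m+n'=3n$, $mn'=n^2+1$ and $m^2+n^2=3mn-1$. The number of $(i,j)\geq(0,0)$ with $i/n'+j/m<1$ is $(m+1)(n'+1)/2-1=\binom{n+2}2-1$. So some curve of degree $n$ has $\ord_1\geq\omega:=\min(n'a,mb)$. Since $P$ is nef, $n(d-3)\geq\omega(1-s_1)$. Moreover $\omega s_1<n'+m=3n$, and the first inequality follows.

Similarly, there are $\binom{mn+2}2-2$ pairs with $i/n^2+j/m^2<1$. So some curve of degree $mn$ has $\ord_1\geq\omega':=\min(n^2a,m^2b)$ and passes through $z_2$. Hence $mn(d-3)\geq\omega'(1-s_1)+u(1-s_2)$. Since $\omega's_1\leq3mn-1$, we get $mnd\geq\omega'+u-u/v$.
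\end{proof}

\subsection{The Riemann--Hurwitz bound.}\label{RH} Assign multiplicities $f_j$ to some initial points of the multiplicity sequences, at which $C$ has multiplicities $m_j$. Suppose that the curves of degree $n<d$ satisfying these conditions form at least a pencil, and put $h=nd-\sum f_jm_j$. Let $m_i'$ be the multiplicity of $C$ at the first point over $z_i$ which was not used. Then
$$\sum(m_i'-1)\leq2h-2.$$
Indeed, two members of the pencil give independent sections of $\mathcal O(h)$ on the normalization of $C$. Their Wronskian has degree $2h-2$ and vanishes to order at least $m_i'-1$ over $z_i$.

\subsection{Lemma. A Bogomolov--Miyaoka--Yau bound.}\label{BMY} {\em Assume $\nu\geq1$. Choose $t_i\in\{\frac12,1\}$ so that at most $\nu-1$ of the cusps with $r_i\neq1$ have $t_i=1$. Then
$$\sum_i\Big(2+t_i-\frac{r_i+t_i}{a_i}-\frac{a_i+t_i+t_i^2/a_i}{b_i}\Big)\leq5-\nu.$$
If $c=2$, the term $(t_1^2-t_1t_2+t_2^2)/\gamma$ may be added to the left side.}

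\begin{proof} Put $W=2K_X+D$. If $r_i=1$, let $\Gamma_i\subset X$ be the total exceptional divisor of the first point of multiplicity one over $z_i$. It is reduced and contains $E_i$. If $r_i\neq1$, let $\Gamma_i=E_i$. In both cases $\Gamma_i^2=K_X\cdot\Gamma_i=-1$. The number $W\cdot\Gamma_i$ is $-1$ in the first case and $0$ in the second.

Let $\Gamma$ be the sum of the $\Gamma_i$ with $t_i=1$. Riemann--Roch gives $\chi(W-\Gamma)\geq1$. Also $h^2(W-\Gamma)=0$, because $(K_X-W+\Gamma)\cdot H=3-d<0$. So $W-\Gamma$ is linearly equivalent to an effective divisor. Pushing forward to $Y$, we see that a multiple of $K_Y+\Delta$ is effective, where $\Delta=\cc+\sum(1-t_i)E_i$.

The pair $(Y,\Delta)$ is log canonical. Therefore $(K_Y+\Delta)^2\leq3e_{\rm orb}(Y,\Delta)$, by \cite[Theorem 0.1]{La}. Here
$$(K_Y+\Delta)^2=P^2-2\sum t_i(1-s_i)-\sum\frac{t_i^2}{a_ib_i},\qquad e_{\rm orb}=1-\sum t_i(1-s_i).$$
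Now use \eqref{nu}. If $c=2$, contract $\cc$ before applying the inequality. This raises the square by $(t_1+t_2)^2/\gamma$ and $e_{\rm orb}$ by $t_1t_2/\gamma$.
\end{proof}

We denote the $i$-th summand by $\theta_i=\theta(a_i,b_i)$ if $t_i=\frac12$, and by $\theta_i'=\theta'(a_i,b_i)$ if $t_i=1$. Thus the primes record the choice of the $t_i$. For fixed $a_i,k_i$ both functions decrease with $r_i$. Evaluating at $r_i=a_i-1$ we find
\begin{equation}\label{theta}
\theta_i\geq\frac78,\qquad \theta_i\geq\frac32-\frac1{k_i+1}\ \ (k_i\geq2),\qquad
\theta_i'\geq2-\frac{a_i+1+1/a_i}{(k_i+1)a_i-1}.
\end{equation}
The first bound is attained only by $(2,3)$. The last one increases with $a_i$ and $k_i$. It follows that $\theta'\geq5/4$ for all types except $(2,3)$ and $(3,5)$, with equality only for $(3,4)$ and $(4,7)$. If $r_i=1$, then $\theta_i'$ itself increases with $a_i$ and $k_i$. For example
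$$\theta'(2,v)=2-\frac7{2v},\qquad\theta'(3,7)=\frac{12}7,\qquad\theta'(3,10)=\frac{19}{10},\qquad\theta'(3,13)=2.$$

\subsection{Corollary.}\label{cor} {\em We have $\nu\leq2$, and $\nu\leq1$ if $c=3$. If $\nu=2$, $u=2$ and $(a,b)\neq(3,5)$, then $v\leq13$.}

\begin{proof} If $c=2$, some $k_i$ is at least $2$, so $\theta_1+\theta_2\geq7/6+7/8>2$. Let $c=3$ and $\nu\geq2$. Suppose that some cusp is different from $(2,3)$ and $(3,5)$, and take $t_i=1$ for it. The sum in \ref{BMY} is at least $5/4+7/8+7/8=3$, so equality holds and $\sum\mu_i\leq22$. If there is no such cusp, then $\sum\mu_i\leq24$. Both are impossible for $d\geq7$. The last claim follows from $5/4+\theta'(2,v)\leq3$.
\end{proof}

\subsection{Lemma. The rank one bound.}\label{KM} {\em Let $c=2$. Let $A$ be a line or a smooth conic, of degree $n$, which meets $C$ only at $z_1$ and $z_2$. Assume that $\alpha_i=\ord_i(A)$ is one of $a_i,b_i$, and let $\beta_i$ be the other one. If $\delta=\alpha_1\beta_2+\alpha_2\beta_1-n^2\beta_1\beta_2$ is positive, then
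$$\frac1{\alpha_1}+\frac1{\alpha_2}+\frac1\gamma+\frac1\delta\geq1.$$}

\begin{proof} Near $z_i$ we may take $A$ as a coordinate axis. On $X$ it joins the tips of the twigs of determinants $\beta_1$ and $\beta_2$. On $Y$ it has self-intersection $-\delta/(\beta_1\beta_2)$. Contracting $A$ and $\cc$ gives a rational surface of Picard number one. Its singular points are cyclic quotients of orders $\alpha_1,\alpha_2,\gamma,\delta$ (order one is allowed). Either $K$ or $-K$ is nef on this surface, so its orbifold Euler number is nonnegative, by \cite{Mi} and \cite[9.2]{KM}. This is the stated inequality.
\end{proof}

\subsection{The semicontinuity of the spectrum.}\label{spec} Let $B$ be a reduced curve of degree $n$ whose complement has Euler number $1$. Equivalently, its total Milnor number is $(n-1)(n-2)$. Normalize spectra to lie in $(0,2)$. Let $N(t)$ be the number of spectral numbers $\leq t$ of all the singular points of $B$. By \cite{Var}, the interval $(l/n,l/n+1)$ contains no more spectral numbers of $B$ than of $x^n+y^n$. Since spectra are symmetric about $1$, this means
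\begin{equation}\label{SS}
N\Big(\frac ln\Big)+N\Big(1-\frac ln\Big)\geq\binom{l-1}2+\binom{n-l-1}2-1\qquad(0<l<n).
\end{equation}

\section{The classification in the case $\cc^2=0$}\label{zero}

\subsection{Theorem.}\label{thmzero} {\em If $c=2$ and $\gamma=0$, then $C$ is of type (g) or (h).}

\begin{proof} The curve $\cc$ is a fibre of a $\bp^1$-fibration of $X$. The curves $E_1,E_2$ are sections, and the twigs are vertical. Since $Y$ has Picard number three, only one fibre of $Y\to\bp^1$ is reducible. Hence one of the two singular points on $E_1$ lies on an irreducible fibre $A$.

The corresponding fibre of $X$ consists of $A$ and at most one twig from each cusp. So $A$ is its only $(-1)$-curve, and $A$ has multiplicity greater than one. Therefore both sections meet this fibre in twigs, in components of multiplicity one. Such a fibre is a chain, and its two twigs have the same determinant (see \cite[\S2.3]{PP1}).

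Thus some integer $m$ occurs in both pairs. By \eqref{basic}, $m(3d-2m)=d^2$. The roots $m=d$ and $m=d/2$ give (g) and (h).
\end{proof}

\section{Classification in the case $\kb=2$}\label{general}

In this section we find the families (i)--(l). We also meet some further candidates, which are eliminated in Section \ref{last}. A `row' always means a row of the table in \ref{table}.

Put
$$x=3d-a-b,\qquad G=d^2-3ad+a^2,\qquad M=\sum_{i\geq2}M_i.$$
Put $R=0$ if $c=2$, and $R=(u-a_3)M_3+a_3(a_3-2)+r_3-1$ if $c=3$. Finally, define $\sigma\geq0$ and $I$ by
$$\begin{array}{lll}
\sigma=d-a-u,& I+r=u+2\sigma-1,&\mbox{if }k=1,\\
\sigma=d-2a,& I+r=4\sigma+(4-k)(a-1)-u-1,&\mbox{if }k\geq2.
\end{array}$$

\subsection{Lemma. The main identity.}\label{identity} {\em We have $x=M+6-k-\nu$ and
\begin{equation}\label{idG}
G+(q-1)x+u^2+r_2+R=(k+\nu-4)u.
\end{equation}
Equivalently,
\begin{equation}\label{idI}
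Iq+r+r_2+R+\sigma(\sigma-3)=(\nu+1-\sigma)u.
\end{equation}}

\begin{proof} The formula for $x$ follows from \eqref{nu}. One checks that $a_iM_i-\mu_i=a_i(a_i-2)+r_i-1$. Hence
$$uM-\sum_{i\geq2}\mu_i=u(u-2)+r_2-1+R.$$
The genus formula gives $\sum_{i\geq2}\mu_i=G+(a-1)x+1$, and \eqref{idG} follows. Substituting $b=ka+r$ and $a=u+q$ turns it into \eqref{idI}.
\end{proof}

Note that $M_i=k_i$ if $a_i=2$, and $M_i\geq3$ otherwise. So $R=0$ if $u=2$. If $c=3$ and $u\geq3$, then $R\geq u-2$, and $R\leq u$ holds only in the following cases:
\begin{equation}\label{third}
\begin{array}{l|c|c|c}
\mbox{type of }z_3&(2,3)&(2,5),\ u\leq4&(2,7)\mbox{ or }(3,3j+1),\ u=3\\ \hline
R&u-2&2u-4&3
\end{array}
\end{equation}
We also put $e=d-a-u$ and $p=2d-a-b-u$. If $k=1$, then $e=\sigma$ and $p=I+1$. If $c=2$, then \eqref{basic} and \eqref{nu} read
\begin{equation}\label{two}
pq+e(u+e)=\gamma(u-1),\quad v=2u+e+p+q+\gamma,\quad\gamma=k+k_2+\nu-3.
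\end{equation}

\subsection{The case $q\geq1$, $k\geq5$.}\label{klarge} By \ref{bez}(c) and \ref{known}(b) we have $5/2<d/a<3$. Since $x\geq5-k$, the assumption $k\geq8$ would give $3d\geq9a-2$, that is, $d\geq3a$. So $k\leq7$. By \ref{bez}(b), $x\geq0$ if $k\leq6$, and $3d\geq8a$ if $k=7$. Clearly $G\neq0$.

\smallskip\noindent
{\bf The subcase $G<0$.} Here $d/a<(3+\sqrt5)/2<8/3$, so $k\leq6$. Put $\Phi=G+(q-1)x+u^2$. By \eqref{idG},
$$\Phi<(k+\nu-4)u\leq4u.$$
Choose consecutive terms $m,n,n'$ of $2,5,13,\dots$ with $n/m<d/a\leq n'/n$. Put
$$\epsilon=md-na\geq1,\qquad\eta=n'a-nd\geq0,\qquad\xi=nd-mb,\qquad w=n\epsilon-u.$$
Then $a=n\epsilon+m\eta>m$. So \ref{bez}(c) applies, and it gives $\xi\geq1$ and $u\leq\max(n\epsilon,m\xi)$. Moreover
$$G=-(\epsilon^2+3\epsilon\eta+\eta^2),\qquad mx=\xi+3\epsilon+\eta,\qquad q=w+m\eta.$$
It follows that
$$\Phi=\eta\xi+(w-1)x+u^2-\epsilon^2.$$

Assume first that $w\leq0$, so that $u\geq5\epsilon$. Put $y=1-w$. Then $\xi\geq y/m$: this is clear if $w=0$, and otherwise $y\leq u\leq m\xi$. Using $m\eta=q-1+y$ we get
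$$m\Phi=(q-1)\xi-y(3\epsilon+\eta)+m(u^2-\epsilon^2)\geq-\frac{y^2}m-3\epsilon y+m(u^2-\epsilon^2).$$
Since $m\geq2$ and $y+3\epsilon\leq u-1$, this gives $\Phi\geq u^2-(u-1)^2/4>4u$, a contradiction.

So $w\geq1$. Suppose $u<2\epsilon$. Then $\epsilon\geq2$, $w-1\geq(n-2)\epsilon$ and $x>3\epsilon/m$. Hence $(w-1)x>9\epsilon^2/2$ and $\Phi>u^2+14>4u$. Thus $u\geq2\epsilon$. If $u\geq5$, then $\Phi\geq u^2-\epsilon^2>4u$. If $u\leq4$ and $n\epsilon\geq10$, then $\Phi\geq u^2-\epsilon^2+5\geq4u$.

There remains $u\leq4$, $(m,n,\epsilon)=(2,5,1)$. Now $x\geq2$ and $\Phi\geq u^2-2u+7>3u$, so $k=6$ and $\nu=2$. If $\eta\geq1$, then $x\geq3$ and $\Phi\geq4u$. If $\eta=0$, then $(a,d)=(5,13)$ and $b\in\{31,32\}$. In that case $\theta_1'+\theta_2>2.2+7/8>3$, against \ref{BMY}.

\smallskip\noindent
{\bf The subcase $G>0$.} Since $G\equiv(a+d)^2\pmod5$, we have $G\neq2,3$. For $a\leq7$ the possibilities are:
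$$\begin{array}{c|ccccccc}
(a,d)&(3,8)&(4,11)&(5,14)&(6,16)&(6,17)&(7,19)&(7,20)\\ \hline
G&1&5&11&4&19&11&29
\end{array}$$

Let $k\leq6$. As $x\geq0$, \eqref{idG} gives $u\leq3$. If $u=3$, then $k+\nu=8$, $x=M-2\geq1$ and $G+(q-1)x\leq2$. So $G=1$ and $a\geq8$, which is absurd. If $u=2$, then $G+(a-3)x=2(k+\nu)-13\leq3$. So $G=1$, and either $(a,d)=(3,8)$ or $x=0$. In both cases $k+\nu=7$. The case $G=1$, $x=0$ is eliminated in \ref{root}. Let $(a,d)=(3,8)$. Then $k=6$ gives row 3. For $k=5$ we have $\nu=2$ and $v\geq11$, so $\theta_1'+\theta_2'>1.7+1.6$, against \ref{BMY}.

Let $k=7$, and put $y=3d-8a=r+x\geq0$. Then $9G=a^2+7ay+y^2$. The genus formula excludes $a=3$, so $a\geq4$ and $G\geq4$. If $\nu=2$, then \ref{BMY} gives $\theta_1'\leq17/8$, and hence
\begin{equation}\label{rbig}
r+1\geq11a/16.
\end{equation}
If $x\geq0$, then \eqref{idG} forces $\nu=2$ and $G\leq5$. So $(a,d)$ is $(4,11)$ or $(6,16)$. Then $r\leq y\leq1$, against \eqref{rbig}.

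If $x<0$, then $1\leq M=x+1+\nu\leq\nu$. So $u=2$ and $G+(a-3)x=2\nu+1$. For $\nu=1$ we get $x=-1$ and $G=a$, that is, $ab=d^2$. So $a$ is a square, and $a\leq9$ because $9G\geq a^2$. This leaves $a=9$, $d=24$, which is row 12. For $\nu=2$ we get $G\in\{a+2,2a-1\}$, hence $a+7y<18$. Together with $y\geq r-2$ and \eqref{rbig}, this gives $a\leq6$. The list of values of $G$ above shows that there is no solution.

\subsection{The case $q=0$.}\label{qzero} Here $u=a\geq3$ and $d=2u+\sigma$. By \eqref{idI}, $\sigma\leq2$. Put $\kappa=k+k_2$.

\smallskip\noindent
{\bf Two cusps.} By \eqref{two}, $\sigma(u+\sigma)=\gamma(u-1)$ and $\kappa=\gamma+3-\nu$. In particular $\sigma\geq1$. If $\sigma=1$, then $u=3$ and $\gamma=2$, and \eqref{idI} gives $\nu=0$. So the septic $C$ has five triple points, against \ref{bez}(a).

If $\sigma=2$, then $(u,\gamma)$ is $(3,5)$, $(4,4)$ or $(7,3)$. By \eqref{idI}, either $\nu=1$ and $r=r_2=1$, or $\nu=2$ and $r+r_2=u+2$.
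\begin{itemize}
\item For $u=7$, five multiplicities have sum at least $33>2d$.
\item For $u=4$, we have $k\leq4$ by \ref{bez}(c). The case $\nu=2$ gives the first two entries of row 10. The case $\nu=1$ gives $(4,17),(4,9)$ and $(4,13),(4,13)$, and for both $\theta_1'+\theta_2'>4$.
\item For $u=3$, we have $\nu=1$. The pair $(3,13),(3,10)$ has $\theta_1'+\theta_2'+1/\gamma=4.1>4$. The pair $(3,19),(3,4)$ is in row 3. The pair $(3,16),(3,7)$ is eliminated in \ref{octic}.
\end{itemize}

\noindent
{\bf Three cusps.} Now $R\geq1$ and $\nu\leq1$, so $\sigma\leq1$.

Let $\sigma=0$. Then $u\geq4$, and $k=k_2=1$ by \ref{bez}(c). The genus formula and \eqref{nu} give
$$\mu_3=(u-1)(2u-r-r_2)=(u-1)(M_3+1-\nu)\geq(u-1)M_3.$$
Since $\mu_3\leq a_3M_3-a_3(a_3-2)$, it follows that $a_3=u$. Then \ref{RH}, applied to the lines through $z_1$, gives $r=1$. So all three cusps are of type $(u,u+1)$, and the genus formula forces $u=2$. This is a contradiction.

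Let $\sigma=1$. Then $\nu=1$ and $r+r_2+R=u+2$, so \eqref{third} applies. The genus formula reads
$$(u-1)(\kappa u+r+r_2-2)+\mu_3=2u(2u-1).$$
If $z_3$ is of type $(2,3)$, then $r+r_2=4$ and $\kappa=4$. The conics through the four points of multiplicity $u$ have $h=2$, and \ref{RH} fails. Otherwise $u-1$ divides $\mu_3-2$, so $u=3$ and $d=7$. The type $(3,3j+1)$ for $z_3$ leads to five triple points. The types $(2,5)$ and $(2,7)$ give $\kappa=4$. Then $k=3$ is row 1. For $k=2$ the cusps are $(3,8),(3,7),(2,5)$ or $(3,7),(3,7),(2,7)$, and $\theta_1+\theta_2'+\theta_3'>4$.

\subsection{The case $q\geq1$, $k\leq4$, $\sigma\geq1$.}\label{ksmall} By \ref{bez}(c), the condition $\sigma\geq1$ is automatic if $k\geq2$. We claim that $I\geq0$. For $k=2$ this follows from $r<a$. For $k=1,3,4$ we have, respectively,
$$I=(d-b-1)+\sigma,\quad I=(2d-b-u)+2\sigma-2,\quad I=(2d-b-1)+(2d-4a-u),$$
and all the brackets are nonnegative by \ref{bez}. In particular $u\leq2\sigma$ if $k=4$.

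Now \eqref{idI} gives $\sigma\leq2$, and it becomes
\begin{equation}\label{idS}
I(q-1)+(I+r)+r_2+R-2=(\nu+1-\sigma)u.
\end{equation}
The values of $I+r$ are:
$$\begin{array}{c|cccc}
&k=1&k=2&k=3&k=4\\ \hline
\sigma=1&u+1&u+2q+1&q+2&3-u\\
\sigma=2&u+3&u+2q+5&q+6&7-u
\end{array}$$
Hence $\sigma=2$ is possible only if $\nu=2$, $k\in\{3,4\}$ and $u\geq3$. Also $\sigma\leq\nu$ if $k=3$.

\smallskip\noindent
{\bf Claim.} {\em If $c=2$, $u\geq3$ and $k\in\{3,4\}$, then $k_2\geq2$ and $\nu\leq1$.}

Suppose $k_2=1$. By \eqref{basic}, $v=(d-a)+(2d-b-u)+\gamma$. For $k=3$ we have $\gamma=\nu+1>\sigma$. So $v>a+2\sigma$, which contradicts $3a+v\leq2d$. For $k=4$ we have $\sigma=\nu=2$, $\gamma=4$ and $u\leq4$. So $v\geq q+7\geq2u$, again a contradiction. Thus $k_2\geq2$. If $\nu=2$, then by \eqref{theta}
$$\theta_1'+\theta_2+\frac3{4\gamma}\geq\frac72-\frac{21}{4(4k+3)}-\frac1{k_2+1}+\frac3{4(k+k_2-1)}>3,$$
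against \ref{BMY}. This proves the claim. In particular $\sigma=1$ from now on.

\smallskip\noindent
{\bf The subcase $k=4$.} Here $u=2$, $r=1$ and $d=2a+1$. For $c=2$ this is the family (k). Suppose $c=3$. The conics through the first four points over $z_1$ have $h=2$. They include twice the tangent line, and this line meets $C$ in one further, smooth point. So the Wronskian of \ref{RH} vanishes at that point, at $z_2$ and at $z_3$. But it has degree two.

\smallskip\noindent
{\bf The subcase $k=3$.} Now \eqref{idS} reads $I(q-1)+q+r_2+R=\nu u$. If $u=2$, then $I=a-r\geq1$. So either $a=3$, which is row 1, or $\nu=2$ and the cusps are $(4,15),(2,15)$, against \ref{cor}. Let $u\geq3$, so that $\nu=1$.

Suppose $c=2$. Since $k_2\geq2$, we have $3a+2u\leq2d$. Therefore $I(q-1)+r_2=u-q\leq2$. If $I\geq1$, the only coprime solution is $(4,13),(3,11)$, which is row 7. If $I=0$, then $r=q+2$, and \eqref{two} gives $(\gamma-1)(u-1)=2q+2$. The solutions are
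$$(5,19),(3,10)\ \mbox{ with }\gamma=4,\qquad(2u-2,7u-6),(u,2u+2)\ \mbox{ with }\gamma=3.$$
In both cases $b+u=2d$, so there is a conic with $\ord_1=b$ and $\ord_2=u$. It is smooth, because lines through $z_1$ have $\ord_1\in\{a,2a\}$. In \ref{KM} we get $\delta=5$ and $\delta=4$ respectively. Since $b\geq15$ and $u\geq3$, the inequality of \ref{KM} fails.

Suppose $c=3$. Then $q=r_2=1$, $r\leq3$, and $z_3$ is of type $(2,3)$. The genus formula shows that $u-1$ divides $5-r$. The first two cusps are therefore one of
$$(4,15),(3,7);\quad(4,13),(3,10);\quad(5,17),(4,9);\quad(6,19),(5,11).$$
The first case is row 8. In the others $\theta_1+\theta_2'+\theta_3>1.5+1.9+7/8>4$.

\smallskip\noindent
{\bf The subcase $k=2$.} By \eqref{idS}, $\nu=2$. So $c=2$, $k_2\geq2$ and $I(q-1)+2q-1+r_2=u$. From $b+2u\leq2d$ we get $r\leq2q+2$, that is, $I\geq u-1$. Hence $q=1$, $r\leq4$ and $r_2=u-1$. From $2a+2u+r_2\leq2d$ we get $u\leq5$. The genus formula shows that $u-1$ divides $9-r$. For $u=2$ it gives $v\geq17$, against \ref{cor}. The other solutions are
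$$(4,9),(3,17);\quad(4,11),(3,14);\quad(5,13),(4,15);\quad(6,13),(5,19).$$
Each of them has $\theta_1'+\theta_2+3/(4\gamma)>3$.

\smallskip\noindent
{\bf The subcase $k=1$.} Here $p=u+2-r\geq2$, and \eqref{idS} reads
$$(p-1)(q-1)+r_2+R=(\nu-1)u+1.$$
So $\nu\geq1$. If $\nu=1$, then $q=r_2=1$, $R=0$ and $d=2u+2$. As $d\geq7$, this implies $u\geq3$, and hence $c=2$. If $\nu=2$, then $c=2$ as well. So $k_2\geq3$, and $b+3u\leq2d$ gives $p+q\geq u$. By \eqref{two}, $(\gamma-1)(u-1)=pq+2$.

Let $\nu=1$. Then $p\geq u-1$, so $\gamma\geq3$ and $k_2\geq4$. Now $a+4u\leq2d$ forces $u=3$, and we obtain row 4.

Let $\nu=2$, so that $(p-1)(q-1)=u+1-r_2\geq2$. If $u=2$, then $v=19$ and $a\geq4$, against \ref{cor}. If $u\geq3$ and $r_2=1$, then $\theta_1'+\theta_2'\geq5/4+19/10>3$. So $r_2\geq2$. From $(p-1)(q-1)\geq p+q-3$ we get $u\leq p+q\leq u+4-r_2$. Consequently
$$(\gamma-3)(u-1)=p+q-u+4-r_2\in[4-r_2,\,8-2r_2].$$
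\begin{itemize}
\item The value $r_2=3$ is impossible, because then $u\geq4$.
\item For $r_2=2$ we get $u\in\{3,5\}$. The coprime solutions are $(5,7),(3,17)$ and $(7,9),(5,22)$.
\item For $r_2=4$ we get $\gamma=3$, $p+q=u\geq5$ and $\min(p,q)=2$. So $v=3u+4$, and $(a,b)$ is $(2u-2,3u-2)$ or $(u+2,u+6)$. Here $\theta_1'>3/2$ and $\theta_2>5/4$.
\end{itemize}
In all these cases $\theta_1'+\theta_2+3/(4\gamma)>3$, against \ref{BMY}.

\subsection{The case $q\geq1$, $\sigma=0$.}\label{sigmazero} Here $k=1$, $d=a+u$ and $p=d-b=u-r$. So $1\leq p\leq u-1$.

\smallskip\noindent
{\bf Two cusps.} By \eqref{two}, $pq=\gamma(u-1)$ and $v=2u+p+q+\gamma$. As $k_2\geq3$, the bound $b+3u\leq2d$ gives $p+q\geq u$. If $p=1$, we obtain the family (i). Let $p\geq2$. If $\gamma=1$, then $(p-1)(q-1)=u-p-q\leq0$. So $q=1$, and we obtain the family (j).

Let $\gamma\geq2$. Then $u\geq3$ and $a\geq u+\gamma$. Apply \ref{KM} to the line through the cusps. We have $\delta=ub-rv=p^2+(p-1)\gamma\geq\gamma+4$, so
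$$\frac1a+\frac1u+\frac1\gamma+\frac1\delta\geq1.$$
For $\gamma\geq3$ the left side is at most $\frac16+\frac13+\frac13+\frac17<1$. For $\gamma=2$ we get $u\leq5$. Then $(u,p)$ is one of $(3,2)$, $(4,2)$, $(4,3)$, $(5,2)$, $(5,4)$. The first gives $(u,v)=(3,12)$, which is not coprime. The last three violate the inequality. The second is row 11.

\smallskip\noindent
{\bf Three cusps.} If $u=2$, then $r=1$, and we obtain the family (l). Let $u\geq3$. The identity \eqref{idI} reads $(p-1)(q-1)+r_2-1+R=\nu u$. So $\nu=1$, the list \eqref{third} applies, and
$$(p-1)(q-1)+r_2-1=u-R\leq2.$$
The genus formula reads
\begin{equation}\label{gen}
(u-1)(v-d)=(a-1)p-\mu_3.
\end{equation}

Let $r_2=3$. Then $z_3$ is of type $(2,3)$, and $p=1$ or $q=1$. If $q=1$, then \eqref{gen} forces $p=2$. In both cases \eqref{gen} gives $a=jr+3$ and $v=(j+1)u+3$ for some $j\geq1$. Consider the curves of degree $j+1$ with multiplicity $j$ at $z_1$, passing through the next $j$ points over $z_1$ and through the first $j+1$ points over $z_2$. They form at least a pencil, and $h=3$. If $r\geq3$, then \ref{RH} gives $2+2+1\leq4$, which is false. So $r=2$ and $u=4$, which is row 9.

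Let $r_2=2$. If $z_3$ is of type $(2,3)$, then $p=q=2$, and \eqref{gen} gives $u=3$. This is row 5. Otherwise $z_3$ is of type $(2,5)$, $u=3$, and $p=1$ or $q=1$. The case $(p,q)=(2,1)$ is row 2. For $p=1$, the first two cusps are $(2j+5,2j+7),(3,3j+8)$ with $j\geq0$. The values $j=0,1$ appear in rows 6 and 10. For $j\geq2$ we have $\theta_1+\theta_2+\theta_3'>1.35+1.41+1.3>4$.

Let $r_2=1$. If $z_3$ is of type $(2,3)$, then $\{p,q\}=\{2,3\}$, and $u-1$ divides $4$ by \eqref{gen}. The first two cusps are one of
$$(6,7),(3,13);\quad(8,11),(5,16);\quad(7,9),(5,16).$$
In each case $\theta_1+\theta_2'+\theta_3>1.28+2+7/8>4$. For the other types in \eqref{third} we have $u\leq4$ and $\theta_3'\geq5/4$. Since $r\leq3$ and $a\geq r+2$, we have $\theta_1\geq\theta(5,8)>1.1$. If $v=u+1$, then $\mu_3\leq6$, so the left side of \eqref{gen} is at most $-6$ and the right side is at least $-3$. Hence $k_2\geq2$ and $\theta_2'\geq12/7$. Once more $\theta_1+\theta_2'+\theta_3'>4$, against \ref{BMY}.

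\section{The remaining candidates}\label{last}

\subsection{Elimination by the spectrum.}\label{table} Let $L$ be the line through $z_1$ and $z_2$, and let $T$ be the tangent line at $z_1$. In row 3, let $Q$ be a conic with $\ord_1(Q)\geq15$. By B\'ezout's theorem $\ord_1(Q)=15$. The conic is smooth, since lines have $\ord_1\leq6$.

In each row below, every auxiliary component of $B$ meets $C$ in exactly two points, and these components meet each other only on $C$. So the complement of $B$ has Euler number $1$, and \eqref{SS} applies with $n=\deg B$.

The singular points of $B$ are Newton nondegenerate. Their spectral numbers below $1$ can therefore be read from the Newton polygons \cite{Sa}. They are the values less than $1$, for integers $i,j\geq1$, of the following functions. Here $(\alpha,\beta)$ is the type of the cusp, with $\alpha<\beta$.
\begin{itemize}
\item At a cusp which lies on no other component: $(\alpha i+\beta j)/(\alpha\beta)$.
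\item At a cusp which lies only on $L$: $(\alpha i+\beta j)/(\alpha\beta+\alpha)$.
\item At $z_1$ in row 6: $(\alpha i+\beta j)/(\alpha\beta+\alpha+\beta)$.
\item At $z_1$ in rows 1 and 7 (with $\rho=2$) and in row 3 (with $\rho=5$):
$$\min\Big\{\frac{i+\rho j}{\rho(\alpha+1)},\ \frac{\alpha i+\beta j}{\alpha(\beta+\rho)}\Big\}.$$
\end{itemize}
The other singular points of $B$ are nodes, which contribute nothing. In the table, a star stands for further cusps of multiplicity $2$ or of type $(3,4)$ or $(3,5)$. All spectral numbers of such cusps exceed $1/2$. The last two columns give the two sides of \eqref{SS}.
$$\begin{array}{r|r|l|l|r|c|r}
&d&\mbox{cusps}&B&l&\mbox{left}&\mbox{right}\\ \hline
1&7&(3,10),*\ \mbox{ or }\ (3,11),*&C+T&4&2+2&5\\
2&7&(4,5),(3,8),(2,5)&C&3&0+2&3\\
3&8&(3,19),*\ \mbox{ or }\ (3,20),*&C+Q&5&5+5&11\\
4&8&(4,5),(3,16)\ \mbox{ or }\ (4,7),(3,13)&C&3&0+5&6\\
5&8&(5,6),(3,11),(2,3)&C&4&2+2&5\\
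6&8&(5,7),(3,8),(2,5)&C+L+T&5&5+5&11\\
7&9&(4,13),(3,11)&C+T&4&2+9&12\\
8&9&(4,15),(3,7),(2,3)&C&4&2+5&8\\
9&9&(5,7),(4,11),(2,3)&C&3&0+9&10\\
10&10&(4,19),(4,7)\ \mbox{ or }\ (4,15),(4,11)&C&5&5+5&11\\
&&\mbox{or }\ (7,9),(3,11),(2,5)&&&&\\
11&11&(7,9),(4,15)&C+L&5&5+14&20\\
12&24&(9,64),(2,3)&C&12&54+54&109
\end{array}$$
The inequality \eqref{SS} fails in every row. So none of these curves exists.

\subsection{Lemma.}\label{root} {\em The case $G=1$, $x=0$ of \ref{klarge} does not occur.}

\begin{proof} In this case $a+b=3d$, $ab=d^2-1$ and $\mu_1=d^2-3d$. By the proof of \ref{bez}(b), some cubic form $F$ has $\ord_1(F)\geq3d$. By B\'ezout's theorem equality holds, and $F$ meets $C$ only at $z_1$. So on the normalization of $C$ we have $F=\lambda^3$, where $\lambda$ is a section of the pull-back of $\mathcal O(1)$ with a $d$-fold zero over $z_1$.

Choose $j\in\{d-2,d-1\}$ not divisible by $3$. We claim that $\lambda^j$ is a section of $\mathcal O_C(j)$. At $z_1$ this holds because $jd$ exceeds the conductor $\mu_1$. At the other cusp it holds because $\lambda$ is locally a cube root of a unit. So $\lambda^j$ is the restriction of a form $F'$ of degree $j$. Since $jd<ab$, the initial form of $F'$ at $z_1$ is not divisible by that of $C$. Hence $\ord_1(F')=jd$.

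Now make the weighted blow-up of $z_1$ alone. The resulting surface has Picard number two, and the strict transform of $C$ has self-intersection $d^2-ab=1$. By the Hodge index theorem, at most one irreducible curve is disjoint from it. The strict transforms of $F=0$ and $F'=0$ are both disjoint from it. So $F$ and $F'$ are powers of one form, whose degree divides $\gcd(3,j)=1$. This linear form has $\ord_1=d$. That is impossible, since $2a<d<3a<b$.
\end{proof}

\subsection{Lemma.}\label{octic} {\em There is no octic with cusps $(3,16)$ and $(3,7)$.}

\begin{proof} Blow up the seven triple points. Let $e_1,\dots,e_5$ be the total exceptional classes over $z_1$, and $e_6,e_7$ those over $z_2$. The strict transform $C_0$ is a smooth rational curve with $C_0^2=1$. So $|C_0|$ defines a birational morphism $\psi$ to $\bp^2$. We take $\psi(C_0)$ as the line at infinity. As for the Geiser involution, the total exceptional classes of $\psi$ are $e_j'=-K-e_j$.

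For $j=1,2,3,4,6$, the class $e_{j+1}'-e_j'=e_j-e_{j+1}$ is an irreducible curve. So $\psi$ blows up a chain of five infinitely near points starting at a point $o_1$, and a chain of two starting at a point $o_2$. The points $o_1,o_2$ correspond to $e_5',e_7'$.

The irreducible curves $e_5$ and $e_7$ map to cubics $N_1$ and $N_2$. Each of them has the line at infinity as a flex tangent, and the two flexes are different. We have $e_i\cdot e_j'=1+\delta_{ij}$. So $N_i$ has multiplicity two at $o_i$ and multiplicity one at the other six points. Multiplicities do not increase under blowing up, so $o_1$ and $o_2$ are distinct points of the affine plane. The intersection numbers of $N_1$ and $N_2$ at these points are $6$ and $3$. As $N_2$ is smooth at $o_1$, the point $o_1$ is a node of $N_1$. Its branches meet $N_2$ with multiplicities $5$ and $1$.

Choose affine coordinates in which $N_1$ is $(x,y)=(t^3-t,t^2-1)$. Then $N_2$ has an equation $f=(x+\beta y)^3+(\mbox{terms of degree}\leq2)$. After replacing $t$ by $-t$ if necessary,
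$$f(t^3-t,t^2-1)=(t-1)^5(t+1)(t-\tau)^3,$$
where $\tau$ is the parameter of $o_2$. Comparing the coefficients of $t^8$ and $t^7$ gives
$$3\beta=-4-3\tau,\qquad3\beta^2-3=3\tau^2+12\tau+5.$$
So $\beta=\tau=-2/3$. This determines $f$, because no conic contains $N_1$. Explicitly,
$$27f=(3x-2y)^3-4(5x^2-10xy+6y^2-2x+2y).$$
At $o_2=(10/27,-5/9)$ we find $\partial_x(27f)=416/27\neq0$. But $N_2$ is singular at $o_2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}.} The case $c=1$ is \cite[Theorem 1.1]{FLMN}. The cases $c\geq4$ and $d\leq6$ are covered by \ref{known}, and the case $c=2$, $\gamma=0$ by \ref{thmzero}. Otherwise $\kb=2$, and \ref{klarge}--\ref{sigmazero} exhaust all possibilities. They yield the families (i)--(l), together with the candidates eliminated in \ref{table}--\ref{octic}. \qed

\begin{thebibliography}{99}

\bibitem{Bod} J. Bodn\'ar, {\em Classification of rational unicuspidal curves with two Newton pairs}, Acta Math. Hungar. 148 (2016).

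\bibitem{DS} K. DeVleming, N. Singh, {\em Rational unicuspidal plane curves of low degree}, arXiv:2311.15922.

\bibitem{Dim} A. Dimca, {\em On rational cuspidal plane curves and the local cohomology of Jacobian rings}, Comment. Math. Helv. 94 (2019).

\bibitem{Fe} T. Fenske, {\em Rational 1- and 2-cuspidal plane curves}, Beitr\"age Algebra Geom. 40 (1999).

\bibitem{FLMN} J. Fern\'andez de Bobadilla, I. Luengo, A. Melle-Hern\'andez, A. N\'emethi, {\em Classification of rational unicuspidal projective curves whose singularities have one Puiseux pair}, in: Real and Complex Singularities, Trends Math., Birkh\"auser, 2007.

\bibitem{FZ} H. Flenner, M. Zaidenberg, {\em On a class of rational cuspidal plane curves}, Manuscripta Math. 89 (1996).

\bibitem{Kash} H. Kashiwara, {\em Fonctions rationnelles de type $(0,1)$ sur le plan projectif complexe}, Osaka J. Math. 24 (1987).

\bibitem{KM} S. Keel, J. McKernan, {\em Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999).

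\bibitem{KP} M. Koras, K. Palka, {\em Complex planar curves homeomorphic to a line have at most four singular points}, J. Math. Pures Appl. 158 (2022).

\bibitem{La} A. Langer, {\em Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. 86 (2003).

\bibitem{MS} T. Matsuoka, F. Sakai, {\em The degree of rational cuspidal curves}, Math. Ann. 285 (1989).

\bibitem{MT} M. Miyanishi, S. Tsunoda, {\em Absence of the affine lines on the homology planes of general type}, J. Math. Kyoto Univ. 32 (1992).

\bibitem{Mi} Y. Miyaoka, {\em The maximal number of quotient singularities on surfaces with given numerical invariants}, Math. Ann. 268 (1984).

\bibitem{Nam} M. Namba, {\em Geometry of projective algebraic curves}, Marcel Dekker, 1984.

\bibitem{Or} S. Yu. Orevkov, {\em On rational cuspidal curves I. Sharp estimate for degree via multiplicities}, Math. Ann. 324 (2002).

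\bibitem{Pa} K. Palka, {\em Cuspidal curves, minimal models and Zaidenberg's finiteness conjecture}, J. Reine Angew. Math. 747 (2019).

\bibitem{PP1} K. Palka, T. Pe\l ka, {\em Classification of planar rational cuspidal curves I. $\mathbb C^{**}$-fibrations}, Proc. London Math. Soc. 115 (2017).

\bibitem{PP2} K. Palka, T. Pe\l ka, {\em Classification of planar rational cuspidal curves II. Log del Pezzo models}, Proc. London Math. Soc. 120 (2020).

\bibitem{Sa} M. Saito, {\em Exponents and Newton polyhedra of isolated hypersurface singularities}, Math. Ann. 281 (1988).

\bibitem{To} K. Tono, {\em On a new class of rational cuspidal plane curves with two cusps}, arXiv:1205.1248.

\bibitem{Var} A. N. Varchenko, {\em On the semicontinuity of the spectrum and an upper bound for the number of singular points of a projective hypersurface}, Soviet Math. Dokl. 27 (1983).

\bibitem{Wak} I. Wakabayashi, {\em On the logarithmic Kodaira dimension of the complement of a curve in $\bp^2$}, Proc. Japan Acad. Ser. A 54 (1978).

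\bibitem{ZO} M. G. Zaidenberg, S. Yu. Orevkov, {\em On rigid rational cuspidal plane curves}, Russian Math. Surveys 51 (1996).

\end{thebibliography}

\end{document}
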